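\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{question}[teo]{Question}
\newtheorem{rem}[teo]{Remark}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\gb}{{\mathfrak b}}
\newcommand{\gt}{{\mathfrak t}}
\newcommand{\lto}{\longrightarrow}
\newcommand{\ol}{\overline}

\title[A second main theorem in every codimension.]{A second main theorem in every codimension for abelian varieties.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a holomorphic map from $\CC^m$ to an abelian variety $A$, with Zariski dense image. We prove a second main theorem, truncated at level one, for $f$ and subvarieties of $A$ of arbitrary codimension $k$. If $A$ is simple and $f$ satisfies a growth condition of Chern--Wu type, it follows that no subvariety of codimension $k$ is omitted by $f$, or even deficient.
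\end{abstract}

\maketitle

\section{Introduction.}

Throughout, $A=\CC^n/\Lambda$ is an abelian variety and $\pi\colon\CC^n\lto A$ is the quotient map. We consider a holomorphic map $f\colon\CC^m\lto A$ and a lift $F\colon \CC^m\lto\CC^n$ of $f$. With $dd^c=\frac{i}{2\pi}\partial\ol\partial$, we put $\omega=dd^c|z|^2$ on $\CC^n$ and on $A$. On the source we put $\alpha=dd^c|y|^2$ and $\alpha_0=dd^c\log|y|^2$, and we write $\BB(r)$ for the ball $|y|<r$.

For an invariant positive $(j,j)$-form $\theta$ on $A$, set
$$
t(r,\theta)=r^{2j-2m}\int_{\BB(r)}f^*\theta\wedge\alpha^{m-j},\qquad
T(r,\theta)=\int_0^r t(s,\theta)\frac{ds}{s}\quad (j\geq 1).
$$
The characteristic functions of $f$ are $t_j(r)=t(r,\omega^j)$ and $T_j(r)=T(r,\omega^j)$. In particular $t_0=1$. For a subvariety $W$ of $A$, let $\eta_W$ be the invariant form Poincar\'e dual to $W$ and let $T(r,W)=T(r,\eta_W)$. This is the mean of the counting functions of the translates of $W$. A second main theorem asserts that $W$ itself is met about as often as an average translate. For curves and divisors one has the following.

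\begin{teo}[Yamanoi \cite{Ya}]\label{yam}
Suppose that $m=1$ and that $f$ has Zariski dense image. Let $D$ be a reduced divisor on $A$, and let $N^{(1)}(r,D)$ count the points of $f^{-1}(D)$ without multiplicity. For every $\epsilon>0$ one has
$$
T(r,D)\leq N^{(1)}(r,D)+\epsilon T_1(r)
$$
for $r$ outside a set of finite measure.
\end{teo}

That such a curve meets every ample divisor was conjectured by Lang and proved by Siu and Yeung \cite{SY1}. Versions of theorem \ref{yam} without truncation at level one are in \cite{SY2} and \cite{NWY1}. For semi-abelian varieties see \cite{NWY1} and \cite{NWY2}, and for divisors and maps of several variables see \cite{Wa1} and \cite{Wa2}.

We are concerned here with subvarieties of codimension $k>1$ and maps of rank at least $k$. Finding a second main theorem in this situation is an old problem of value distribution theory; see \cite{Gr} and \cite{St2} for the background. The classical results, due to Chern \cite{Ch}, Stoll \cite{St1} and Wu \cite{Wu2}, assume that the characteristic of order $k-1$ is small compared with that of order $k$. They conclude that $f$ meets \emph{almost every} member of a homogeneous family of subvarieties. The exceptional set has since been bounded in terms of capacity (see \cite{MSS} and \cite{BS}). These results give no information about one prescribed subvariety. For a prescribed subvariety of $A$ and a \emph{linear} map $F$, the existence of intersections was proved by Gallinaro \cite{Ga}.

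The statement of theorem \ref{yam} cannot be carried over unchanged. Indeed, Buzzard and Lu \cite{BL} constructed maps of rank two from $\CC^2$ to any abelian surface which omit a point. We show that one additional term, involving $t_{k-1}$, is enough.

Let $W$ be irreducible of codimension $k$ and let $Z$ be a proper Zariski closed subset of $W$ containing its singular locus. Let $Y$ be the set of $y\in\CC^m$ with $|y|>1$ such that $f(y)\in W\setminus Z$ and $f$ is transverse to $W$ at $y$. It is a submanifold of codimension $k$, and we define
$$
N(r,W\setminus Z)=\int_Y\log^+\frac{r}{|y|}\ \alpha_0^{m-k}.
$$
Thus only transverse intersections are counted, each of them once.

\begin{teo}\label{main}
Suppose that $f$ has Zariski dense image and generic rank at least $k\geq1$. There is a set $\cE\subset[1,\infty)$ of finite logarithmic measure such that, for all $W$ and $Z$ as above,
$$
T(r,W)\leq N(r,W\setminus Z)+t_{k-1}(r)\bigl(\log T_1(r)\bigr)^{4m+9}+o\bigl(T_k(r)\bigr)
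$$
as $r\to\infty$ outside $\cE$.
\end{teo}

For $k=1$ the middle term is $o(T_1(r))$, so that we recover theorem \ref{yam} up to the size of the exceptional set. In general, consider the condition
\begin{equation}\label{growth}
t_{k-1}(r)\bigl(\log T_1(r)\bigr)^{4m+9}=o\bigl(T_k(r)\bigr)
\end{equation}
as $r\to\infty$ in some set of infinite logarithmic measure. It differs from the classical condition by a logarithmic factor. Put $M_j(r)=r^j\sup_{\BB(r)}\|\wedge^jdF\|$. Then \eqref{growth} holds as soon as $M_k/M_{k-1}\geq(\log M_1)^{4m+6}$ for large $r$ (remark \ref{maxmod}). No bound on the order of $f$ is required.

\begin{teo}\label{picard}
Suppose that $f$ has generic rank at least $k$ and satisfies \eqref{growth}. Suppose also that $A$ is simple, or that $k=n$. Then for every irreducible $W$ of codimension $k$ and every $Z$ as above,
$$
\limsup_{r\to\infty}\frac{N(r,W\setminus Z)}{T(r,W)}\geq1.
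$$
In particular $f(\CC^m)\cap W$ is Zariski dense in $W$. If $k=n$, then $f$ is surjective.
\end{teo}

The main analytic tool is a form of Bloch's covering theorem in several variables, which may be useful elsewhere. Let $F$ be a holomorphic map from an open set $U\subset\CC^k$ to $\CC^n$. A \emph{flat chart of radius $R$} at $y\in U$ is an injective holomorphic map $h$ from $\BB(R)\subset\CC^k$ to $U$, with $h(0)=y$, such that $\iota=d(F\circ h)_0$ is an isometric embedding and
$$
\|d(F\circ h)_\zeta-\iota\|\leq|\zeta|/R\qquad(\zeta\in\BB(R)).
$$

\begin{teo}\label{bloch}
Let $M\geq2$, $1/M\leq\delta\leq1$ and $R\geq1$. Let $F$ be a holomorphic map from $\BB(e^{2\delta})\subset\CC^k$ to $\CC^n$, where $k\leq n$, with $|F|\leq M$. Let $X$ be the set of points of $\BB(1)$ at which there is no flat chart of radius $R$ with values in $\BB(e^\delta)$. Then
$$
\int_X\log\frac1{|y|}\,F^*\omega^k\leq C\Bigl(1+R^2(\log M)^2\int_{\BB(1)}F^*\omega^{k-1}\wedge\alpha\Bigr),
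$$
where $C$ depends only on $n$.
\end{teo}

The usual Bloch theorems in several variables, such as that of \cite{Wu1}, assume a pointwise bound on the distortion of $F$. There is no such assumption here.

Theorem \ref{main} is obtained as follows. By theorem \ref{bloch}, which is proved in section \ref{sbloch}, most of the image of $f$ consists of large and nearly linear pieces. In section \ref{slinear} we use the Ax--Schanuel theorem to compute the density with which a linear flow meets a subvariety. A nearly linear piece may, however, lie close to a coset of an abelian subvariety which meets $W$ improperly, and then the linear flow does not determine the count. We treat this in section \ref{snearly} by replacing $W$ with a flat limit of its fibres. What makes this possible is a bound for the proximity of $f$ to a divisor, proved in section \ref{sgrowth} by the jet method of \cite{SY2} and \cite{NWY1}.

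The theorems give lower bounds only; upper bounds of B\'ezout type are known to fail in higher codimension \cite{CS}. We have not tried to optimise the exponent $4m+9$. Compactness of $A$ is used at several points, and we leave the following open.

\begin{question}
Does theorem \ref{main} extend to semi-abelian varieties, with characteristic functions taken on a compactification adapted to $W$?
\end{question}

\section{Proof of theorem \ref{bloch}.}\label{sbloch}

In this section $c,C,C_1,\dots$ are positive constants depending only on $n$. As $M\geq2$, constant factors can be absorbed into powers of $M$.

\subsection{The radius of univalence.}

For any $k$-plane in $\CC^n$ there are linear coordinates in which all its Pl\"ucker coordinates $p_I$ are non-zero and distinct. We can therefore cover the Grassmannian by finitely many open sets $\cU$, each with a system of linear coordinates in which this holds on all of $\ol{\cU}$.

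The set where $\|\wedge^kdF\|\leq1$ contributes at most $C$ to the integral over $X$. It is thus enough to fix $\cU$ and to bound the contribution of
$$
G=\{y\in\BB(1):\|\wedge^kdF_y\|>1,\ dF_y(\CC^k)\in\cU\},
$$
which we assume to be non-empty. In the coordinates attached to $\cU$, let $u=(F_1,\dots,F_k)$, let $J_0=\det du$, and let $J_I$ run over the other $k\times k$ minors of $dF$. Put
$$
\Delta=J_0\prod_IJ_I(J_I-J_0),\qquad \Omega=\BB(e^\delta)\setminus\{\Delta=0\}.
$$
On $G$ we have $|\Delta|\geq c$, and the forms $F^*\omega$ and $dd^c|u|^2$ are comparable.

The manifold $\Omega$ is Stein and $u\colon\Omega\lto\CC^k$ is a local biholomorphism. For $y\in\Omega$, let $\tau(y)$ be the radius of the largest ball centred at $u(y)$ on which $u$ has an inverse branch with values in $\Omega$ sending $u(y)$ to $y$. By Oka's theorem on the boundary distance of Stein Riemann domains (see \cite{Ho}, section 5.4), the function $-\log\tau$ is plurisubharmonic on $\Omega$.

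In the local coordinates $u$, the function $\tau$ is $1$-Lipschitz. The largest ball has a boundary point to which the inverse branch does not continue, and $\tau$ decreases at unit rate as one moves towards that point. Hence the gradient of $\tau$ in these coordinates has length $1$ almost everywhere. It follows that, almost everywhere on $G$,
\begin{equation}\label{gradient}
d\log\tau\wedge d^c\log\tau\wedge F^*\omega^{k-1}\geq c\,\tau^{-2}F^*\omega^k.
\end{equation}

\begin{lem}\label{radius}
On $\Omega\cap\BB(e^{\delta/2})$ one has $M^{-C}|\Delta|^2\leq\tau\leq M^C$.
\end{lem}
\begin{proof}
The upper bound holds because $|u|\leq CM$. By Cauchy's inequalities, the first and second derivatives of $F$ are at most $M^C$ on $\BB(e^\delta)$. In particular the least singular value $\sigma$ of $du_y$ is at least $M^{-C}|\Delta(y)|$.

Consider the ball of centre $y$ and radius $\varrho=M^{-C_1}|\Delta(y)|$. If $C_1$ is large, this ball lies in $\Omega$, and $\|du-du_y\|\leq\sigma/2$ on it. Then $u$ is injective on the ball, and its image contains the ball of centre $u(y)$ and radius $\sigma\varrho/2$.
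\end{proof}

\begin{prop}\label{energy}
Let $S=\int_{\BB(1)}F^*\omega^{k-1}\wedge\alpha$. Then
$$
\int_G\tau^{-2}\log\frac1{|y|}\,F^*\omega^k\leq C(\log M)^2S.
$$
\end{prop}
\begin{proof}
The functions $v_1=\log|\Delta|$ and $v_2=3\log|\Delta|-\log\tau$ are plurisubharmonic on $\Omega\cap\BB(e^{\delta/2})$. By lemma \ref{radius} they are at most $C\log M$, they tend to $-\infty$ along $\{\Delta=0\}$, and they exceed $-C_2\log M$ on $G$. Therefore
$$
w_i=\max(v_i+C_2\log M,0)
$$
is a locally Lipschitz plurisubharmonic function on $\BB(e^{\delta/2})$, and $0\leq w_i\leq C\log M$.

Let $\Theta=F^*\omega^{k-1}$. The Lelong--Jensen formula gives
$$
\int_{\BB(1)}\log\frac1{|y|^2}\,dd^c(w_i^2)\wedge\Theta
=\int_{\partial\BB(1)}w_i^2\,d^c|y|^2\wedge\Theta-\int_{\BB(1)}w_i^2\,\alpha_0\wedge\Theta .
$$
The measure $d^c|y|^2\wedge\Theta$ on $\partial\BB(1)$ is positive, of mass $S$ by Stokes' theorem. The right hand side is thus at most $C(\log M)^2S$. Since $dd^c(w_i^2)\geq2\,dw_i\wedge d^cw_i$, we obtain
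$$
\int_{\BB(1)}\log\frac1{|y|}\,dw_i\wedge d^cw_i\wedge\Theta\leq C(\log M)^2S.
$$
On $G$ we have $d\log\tau=3\,dw_1-dw_2$. We conclude by the Cauchy--Schwarz inequality and \eqref{gradient}.
\end{proof}

\subsection{Construction of the charts.}

By proposition \ref{energy}, the part of $G$ where $\tau<C_3R$ contributes at most $CC_3^2R^2(\log M)^2S$. It remains to see that, for $C_3$ large, no point $y\in G$ with $\tau(y)\geq C_3R$ lies in $X$.

Let $g$ be the inverse branch of $u$ on the ball of centre $u(y)$ and radius $C_3R$. The functions $(J_I/J_0)\circ g$ take their values in $\CC\setminus\{0,1\}$, and their values at the centre lie in a fixed compact subset of $\CC\setminus\{0,1\}$. By Schottky's theorem and Cauchy's inequalities, their derivatives are at most $C/(C_3R)$ on the ball of half the radius. By Cramer's rule, each non-constant entry of the matrix $d(F\circ g)$ is one of these functions, up to sign.

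As $dF_y(\CC^k)\in\cU$, there is a linear map $a$ with $\|a\|,\|a^{-1}\|\leq C$ such that $d(F\circ g)_{u(y)}\circ a$ is isometric. For $C_3$ large, $h(\zeta)=g(u(y)+a\zeta)$ is a flat chart of radius $R$. Theorem \ref{bloch} is proved.

\section{Growth estimates and proximity to a divisor.}\label{sgrowth}

In this section $f$ and $k$ are as in theorem \ref{main}. We write
$$
\ell=\log T_1(r),\qquad\delta=\ell^{-2}.
$$
Implied constants do not depend on $r$.

\begin{lem}\label{borel}
There is a set $\cE$ of finite logarithmic measure such that the following hold for $r\notin\cE$.
\begin{enumerate}
\item $\log r\ll\ell$, and $F$ and each of its partial derivatives are bounded by $e^{O(\ell)}$ on $\BB(re^{2\delta})$.
\item $\delta\,t_k(re^\delta)\leq e\,T_k(r)$.
\item $\sup_{\BB(r)}\|\wedge^kdF\|^2\ll\ell^{4m+2}r^{-2k}T_k(r)$.
\end{enumerate}
\end{lem}
\begin{proof}
Up to a constant factor, $r^{-2j}t_j(r)$ is the mean over $\BB(r)$ of the plurisubharmonic function $\|\wedge^jdF\|^2$. It is therefore non-decreasing, and $T_j(r)\gg r^{2j}$ for $1\leq j\leq k$. This gives $\log r\ll\ell$.

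We use Borel's lemma: if $h$ is continuous, increasing and unbounded, and $c>0$, then $h(r\exp(c/\log^2h(r)))\leq e\,h(r)$ outside a set of finite logarithmic measure. So we may assume that $T_1(re^{4\delta})\leq eT_1(r)$. By Jensen's formula the mean of $|F|^2$ on $\partial\BB(r)$ is $2T_1(r)+|F(0)|^2$. The sub-mean value inequality then gives $|F|^2\ll\delta^{-2m}T_1(r)$ on $\BB(re^{3\delta})$, and (1) follows from Cauchy's inequalities.

By (1) we have $\log T_k(r)\ll\ell$. Applying Borel's lemma to $T_k$ with $c$ large, we may assume that $T_k(re^{2\delta})\leq eT_k(r)$. This implies (2). Finally, the sub-mean value inequality on balls of radius $\delta r$ bounds the supremum in (3) by $O(\delta^{-2m}r^{-2k}t_k(re^\delta))$. So (3) follows from (2).
\end{proof}

\begin{rem}\label{maxmod}
In the notation of the introduction, $t_{k-1}\ll M_{k-1}^2$ and $\ell\ll\log M_1$, while (3) says that $M_k^2\ll\ell^{4m+2}T_k$. This proves the sufficient condition for \eqref{growth} given there.
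\end{rem}

\begin{prop}\label{prox}
Let $s$ be a non-zero section of a hermitian line bundle on $A$, with $\|s\|\leq1$. For $r\notin\cE$, the mean of $\log(1/\|s\circ f\|)$ over $\BB(r)$ is $O(\ell)$.
\end{prop}
\begin{proof}
There are countably many proper abelian subvarieties of $A$, and $f(\CC^m)$ lies in no translate of any of them. Hence there are $y_0$ and a unit vector $v$ such that $dF_{y_0}(v)$ is tangent to none of them. By the Bloch--Ochiai theorem (\cite{Ko}, section 3.9), the Zariski closure of an entire curve in $A$ is a translate of an abelian subvariety. So the curve $\zeta\mapsto f(y_0+\zeta v)$ is Zariski dense.

For $l\geq1$, let $X_l\subset A\times(\CC^n)^l$ be the algebraic set of pairs $(x,j)$ such that $s$ vanishes to order greater than $l$ at $\zeta=0$ along the curve
$$
\zeta\mapsto x+\pi(j_1\zeta+\dots+j_l\zeta^l).
$$
Let $j(y)$ be the tuple of Taylor coefficients of orders $1,\dots,l$ of $F(y+\zeta v)$. The fibres of the $X_l$ over $j(y_0)$ form a decreasing sequence of closed subsets of $A$. Their intersection is empty, because $s$ vanishes identically on no translate of a Zariski dense curve. We fix $l$ for which the fibre is empty.

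As $A$ is complete, the projection of $X_l$ to $(\CC^n)^l$ is Zariski closed. Let $P$ be a polynomial which vanishes on this projection but not at $j(y_0)$. Then $\psi(y)=P(j(y))$ is a non-zero entire function.

Cover $A$ by finitely many compact sets, each contained in an affine open set $U$ on which the bundle is trivial and $s$ is given by a function $\sigma$. The Taylor coefficients $\sigma_0,\dots,\sigma_l$ of $\sigma$ along the above curves are regular functions on $U\times(\CC^n)^l$. By the Nullstellensatz, a power $P^N$ lies in the ideal which they generate.

Let $\varrho=e^{-C\ell}$ with $C$ large, and let $y\in\BB(re^\delta)$. By lemma \ref{borel}(1), for one of the $\sigma$ the function $\sigma(f(y+\zeta v))$ is holomorphic on $|\zeta|<4\varrho$, with modulus comparable to $\|s(f(y+\zeta v))\|$. Moreover it has a Taylor coefficient of order at most $l$ and of modulus at least $|\psi(y)|^Ne^{-O(\ell)}$. Its maximum on $|\zeta|\leq\varrho$ then has a lower bound of the same form. We apply the sub-mean value inequality to the logarithm of its modulus, on the disc of radius $2\varrho$ centred at a point where the maximum is attained. This gives
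$$
\frac1{\varrho^2}\int_{|\zeta|<\varrho}\log\frac1{\|s(f(y+\zeta v))\|}\,dd^c|\zeta|^2\ll\ell+\log^+\frac1{|\psi(y)|}.
$$

Now take the mean over $y\in\BB(re^\delta)$. On this ball $\log|\psi|\leq O(\ell)$, and the mean of $\log|\psi|$ is bounded below, being a non-decreasing function of the radius. So the right hand side has mean $O(\ell)$. Since $\BB(re^\delta)+\zeta v$ contains $\BB(r)$ for $|\zeta|<\varrho$, the proposition follows from Fubini's theorem.
\end{proof}

\section{Intersections with a linear flow.}\label{slinear}

We need the Ax--Schanuel theorem in the following form.

\begin{teo}[Ax \cite{Ax}]\label{ax}
Let $\Sigma$ be a connected, locally closed complex submanifold of $\CC^n$. Let $B'$ be the smallest abelian subvariety of $A$ a translate of which contains $\pi(\Sigma)$. The Zariski closure of $\{(z,\pi(z)):z\in\Sigma\}$ in $\CC^n\times A$ has dimension at least $\dim\Sigma+\dim B'$.
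\end{teo}

Let $L\subset\CC^n$ be a complex subspace of dimension $k$. Let $B$ be the Zariski closure of $\pi(L)$, with Lie algebra $\gb$ and dimension $b$. Let $\TT\subset B$ be the topological closure of $\pi(L)$, with Lie algebra $\gt$ and Haar probability measure $da$. The real torus $\TT$ may be smaller than $B$. The point of this section is that its results hold on \emph{every} coset of $\TT$.

\begin{lem}\label{null}
Let $Z'\subset B$ be an algebraic subset of codimension greater than $k$ and let $x\in B$. For almost all $a\in\TT$, the set $x+a+\pi(L)$ does not meet $Z'$.
\end{lem}
\begin{proof}
Suppose the contrary. Put $V=\gt+i\gt$ and $\Sigma_0=\{z\in V:x+\pi(z)\in Z'\}$. The image of $\Sigma_0$ in $V/L$ contains a subset of $\gt/L$ of positive measure. As $\gt/L$ spans $V/L$ over $\CC$, a complex submanifold of positive codimension in $V/L$ meets $\gt/L$ in a null set. Now $\Sigma_0$ is a countable union of connected complex submanifolds on which the projection to $V/L$ has constant rank. On one of them, say $\Sigma$, the projection must be a submersion.

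Let $B'\subset B$ be attached to $\Sigma$ by theorem \ref{ax}, with Lie algebra $\gb'$. Then $\Sigma$ lies in a translate of $V\cap\gb'$, so that $V=L+(V\cap\gb')$. Hence $L$, $\gt$ and $V$ have the same image in $\gb/\gb'$. The image of $\TT$ in $B/B'$ is therefore an abelian subvariety, and by Zariski density it is $B/B'$. Thus $\dim(V\cap\gb')=\dim V-b+\dim B'$. Theorem \ref{ax} gives
$$
\dim(V\cap\gb')+\dim Z'\geq\dim\Sigma+\dim B'\geq\dim V-k+\dim B'.
$$
So $\dim Z'\geq b-k$, a contradiction.
\end{proof}

For a cycle $C$ of codimension $k$ in $B$, or in $A$, with dual invariant form $\eta_C$, define $\rho_C(L)$ by
$$
\eta_C|_L=\rho_C(L)\,\omega^k|_L.
$$
Let $\Omega_L$ be the invariant form on $B$ obtained by pulling back a volume form of $\gb/L$. We normalise it so that its product with $\omega^k|_L$ is the Haar probability measure of $B$. For $C\subset B$ we then have
\begin{equation}\label{rho}
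\int_C\Omega_L=\int_B\eta_C\wedge\Omega_L=\rho_C(L).
\end{equation}
The same formula holds with $A$ in place of $B$. Let $K$ be the open unit ball of $L$; it has volume $1$ for $\omega^k$.

\begin{prop}\label{linear}
Let $C\subset B$ be an irreducible subvariety of codimension $k$, and let $Z'$ be a proper closed subset of $C$ containing its singular locus. For $x\in B$, let $n(x)$ be the number of $z\in K$ such that $x+\pi(z)$ is a point of $C\setminus Z'$ at which $L$ is transverse to $C$. Then for every $x\in B$,
$$
\int_\TT n(x+a)\,da=\rho_C(L).
$$
\end{prop}
\begin{proof}
If $L$ is nowhere transverse to $C$, both sides vanish by \eqref{rho}. Otherwise we may enlarge $Z'$ so that $L$ is transverse to $C$ outside $Z'$. The sets counted by $n$ are discrete, and they form a family definable in the o-minimal structure $\RR_{an}$. By uniform finiteness (\cite{VDD}, chapter 3), $n$ is bounded. Write $\ol n(x)$ for the integral in the statement.

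The map $(z,w)\mapsto w-\pi(z)$ from $K\times(C\setminus Z')$ to $B$ is a local biholomorphism, and its fibre over $x$ has $n(x)$ points. For a character $\gamma$ of $B$ which is trivial on $\TT$, a change of variables gives
$$
\int_B\ol n(x)\gamma(x)\,dx=\int_Bn(x)\gamma(x)\,dx=\int_C\gamma\,\Omega_L.
$$
If $\gamma\neq1$, then $\gamma=e^{i\xi}$ for a non-zero real linear form $\xi$ on $\gb/L$. We can write $\Omega_L=d\xi\wedge\Omega'$ with $\Omega'$ invariant. So $\gamma\,\Omega_L$ is exact, and its integral over $C$ is zero. Together with \eqref{rho}, this shows that $\ol n=\rho_C(L)$ almost everywhere.

It remains to prove that $\ol n$ is continuous. Fix $x$. By lemma \ref{null}, for almost all $a$ the set $x+a+\pi(L)$ misses $Z'$. For these $a$, only countably many $z\in L$ satisfy $x+a+\pi(z)\in C$, so almost every translate of $\partial K$ in $L$ contains no such $z$. Since $da$ is invariant under $\pi(L)$, Fubini's theorem shows that for almost all $a$ the set $x+a+\pi(\partial K)$ misses $C$.

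When both conditions hold, $n$ is constant near $x+a$ by the implicit function theorem. Dominated convergence now shows that $\ol n$ is continuous at $x$.
\end{proof}

\section{Intersections with a nearly linear map.}\label{snearly}

We fix $W$ and $Z$ as in theorem \ref{main}. A point $\zeta$ is a \emph{good point} of a holomorphic map $\varphi$ to $A$ if $\varphi(\zeta)\in W\setminus Z$ and $\varphi$ is transverse to $W$ at $\zeta$.

\subsection{Limits of fibres.}

Let $B$ be an abelian subvariety of $A$, with Lie algebra $\gb$ and dimension $b$, and let $q\colon A\lto Q=A/B$ be the quotient map. We attach to $B$ an effective divisor $D_B$ on $Q$. If $q(W)\neq Q$, we take $D_B=0$. Suppose from now on that $q(W)=Q$.

Choose a smooth point $w$ of $W$ at which $q|_W$ is a submersion. Then $T_wW\cap\gb$ has dimension $b-k$. Choose $b$ linear forms on $\CC^n$ which restrict to coordinates on $\gb$, in such a way that any $b-k$ of them are independent on $T_wW\cap\gb$. Let $\lambda\colon\CC^n\lto\CC^{b-k}$ run over the maps given by $b-k$ of these forms. Every subspace of $\gb$ of dimension $b-k$ is mapped isomorphically by at least one $\lambda$.

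Let $Z_B$ be the union of $Z$ and the set of smooth points of $W$ at which some $(dq,\lambda)$ is not an isomorphism on the tangent space of $W$. It is a proper closed subset of $W$.

Let $U\subset Q$ be a dense Zariski open set over which $W$ and $Z_B$ are flat. Sending $t$ to $t$ and the fibres of $W$ and $Z_B$ over $t$ defines a morphism
$$
\mathbf p\colon U\lto Q\times{\rm Hilb}(A)\times{\rm Hilb}(A).
$$
Let $P$ be the closure of its image, an irreducible projective variety. A point $p\in P$ gives subschemes $Z_p\subset W_p$ of a fibre of $q$. By flatness, $\dim Z_p<b-k$ and the support of $W_p$ has pure dimension $b-k$. The supports vary upper semicontinuously with $p$, and the cycle $[W_p]$ varies continuously. For $p\in\mathbf p(U)$, this cycle is the generically transverse intersection of $W$ with a fibre of $q$. Hence, for every $p\in P$, the class of $[W_p]$ in its fibre is the restriction of $\eta_W$.

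Embed $P$ in a projective space so that no coordinate $x_i$ and no difference $x_i-x_j$ with $i\neq j$ vanishes identically on $P$. Choose $D_B$ so that $Q\setminus D_B$ is contained in $U$ and none of these linear forms vanishes at a point of $\mathbf p(Q\setminus D_B)$. The functions $(x_i/x_j)\circ\mathbf p$ then omit $0$, $1$ and $\infty$ on $Q\setminus D_B$. Montel's theorem gives the following.

\begin{lem}\label{montel}
If $d_i\to\infty$ and $\psi_i\colon\BB(d_i)\lto Q\setminus D_B$ are holomorphic, then the oscillation of $\mathbf p\circ\psi_i$ on any fixed ball tends to zero.
\end{lem}

For every $B$, we choose a hermitian metric on $\mathcal O(D_B)$ for which the canonical section has norm at most $1$. We denote by $s_B$ the pull-back of this section to $A$, with the pulled back metric.

\subsection{Counting good points.}

\begin{prop}\label{nearly}
Let $R_i\to\infty$, and let $\Phi_i$ be holomorphic maps from $\BB(4R_i)\subset\CC^k$ to $\CC^n$. Suppose that $\sup\|d\Phi_i-\iota\|\to0$, where $\iota$ is an isometric embedding with image $L$. Let $B$ be the Zariski closure of $\pi(L)$, put $\varphi_i=\pi\circ\Phi_i$, and suppose that
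$$
\log\|s_B(\varphi_i(0))\|=o(R_i^2).
$$
Then $\varphi_i$ has at least $(\rho_W(L)-o(1))R_i^{2k}$ good points in $\BB(R_i)$.
\end{prop}
\begin{proof}
If $q(W)\neq Q$, some translate of $B$ misses $W$. Then $\eta_W|_B=0$ and $\rho_W(L)=0$. We therefore assume that $q(W)=Q$. It suffices to show that every subsequence has a further subsequence along which the bound holds.

\emph{Step 1: most points are far from the divisor.}
The derivatives of $q\circ\varphi_i$ tend to zero uniformly. So does the pull-back of the curvature form of $\mathcal O(D_B)$, whose characteristic function at radius $3R_i$ is thus $o(R_i^2)$. By the Poincar\'e--Lelong and Jensen formulas and the assumption at $0$, the counting function at radius $3R_i$ of the divisor $D_i=(q\circ\varphi_i)^*D_B$ is $o(R_i^2)$. Hence $D_i\cap\BB(2R_i)$ has volume $o(R_i^{2k})$.

Let $d_i(\zeta)\in[0,\infty]$ be the distance from $\zeta$ to $D_i$, and fix $c>0$. If $d_i(\zeta)\leq c$, then by Lelong's inequality the part of $D_i$ within distance $c+1$ of $\zeta$ has volume at least $1$. By Fubini's theorem, such points $\zeta$ fill a proportion $o(1)$ of $\BB(R_i)$.

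\emph{Step 2: an invariant measure.}
Let $n_i(\zeta)$ be the number of good points at distance less than $1$ from $\zeta$. Let $\nu_i$ be the image of the uniform probability measure on $\BB(R_i-1)$ under the map
$$
\zeta\mapsto\bigl(\varphi_i(\zeta),\ \mathbf p(q(\varphi_i(\zeta))),\ d_i(\zeta),\ n_i(\zeta)\bigr),
$$
which is defined off $D_i$. We may assume that $\nu_i$ converges to a probability measure $\nu$ on the compact space $A\times P\times[0,\infty]^2$, with coordinates $(x,p,d,n)$. On the support of $\nu$, the point $x$ and the scheme $W_p$ lie in the same fibre of $q$, and $d=\infty$ by step 1.

Translating $\zeta$ by a fixed vector $\zeta'$ changes the uniform measure by $o(1)$ in total variation. It changes $x$ by $\pi(\iota\zeta')+o(1)$. By step 1 and lemma \ref{montel}, it changes $p$ by $o(1)$ outside a set of measure $o(1)$. So the projection of $\nu$ to $A\times P$ is invariant under translation of $x$ by $\pi(L)$, hence by $\TT$.

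Consider the $z\in K$ such that $x+\pi(z)$ lies outside $Z_p$ and is a smooth point of the support of $W_p$, at which $L$ is transverse to that support inside the fibre of $q$. Let $n^*(x,p)$ be their number, each being counted with the multiplicity in $[W_p]$ of the component through $x+\pi(z)$. Applying proposition \ref{linear} to each component of $W_p$, we see that the mean of $n^*(x+a,p)$ over $a\in\TT$ is $\rho_W(L)$. By invariance,
\begin{equation}\label{mean}
\int n^*(x,p)\,d\nu=\rho_W(L).
\end{equation}

\emph{Step 3: $n\geq n^*(x,p)$ on the support of $\nu$.}
A point $(x,p,\infty,n)$ of the support is the limit of the values of our maps at some points $\zeta_i$. Let $\iota\zeta'$ be one of the points counted by $n^*(x,p)$, with multiplicity $\mu$, and let $w=x+\pi(\iota\zeta')$. It is enough to find, for large $i$, $\mu$ distinct good points of the form $\zeta_i+\zeta'+o(1)$.

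Choose $\lambda$ which is an isomorphism on the tangent space at $w$ of the support of $W_p$. Take holomorphic coordinates $(t,\lambda,\lambda')$ on $A$ centred at $w$, where $t$ comes from $Q$ and $\lambda'\in\CC^k$, in which this support is $\{t=0,\ \lambda'=0\}$. Take small polydiscs $\Pi$ and $\Pi'$ for the variables $\lambda$ and $\lambda'$, such that $\{0\}\times\ol\Pi\times\ol{\Pi'}$ misses $Z_p$.

Let $\zeta$ vary in a small ball $O$ centred at $\zeta'$, and put $t_i(\zeta)=q(\varphi_i(\zeta_i+\zeta))$. By lemma \ref{montel}, $\mathbf p(t_i(\zeta))\to p$ uniformly on $O$. Consider
$$
\Gamma_i=\{(\zeta,\lambda,\lambda')\in O\times\Pi\times\Pi':(t_i(\zeta),\lambda,\lambda')\in W\}.
$$
On $\Gamma_i$ the coordinate $\lambda'$ tends to zero uniformly. For large $i$, the projection of $\Gamma_i$ to $O\times\Pi$ is therefore proper, and it has degree $\mu$ by continuity of the cycles. The corresponding points of $W$ lie outside $Z_B$, where $(t,\lambda)$ are local coordinates on $W$. So the projection is an unramified covering. Consequently $\Gamma_i$ is the disjoint union of $\mu$ holomorphic graphs $\lambda'=g_{ij}(\zeta,\lambda)$, with $g_{ij}\to0$ uniformly.

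For each $j$, the maps
$$
\zeta\mapsto\lambda'(\varphi_i(\zeta_i+\zeta))-g_{ij}\bigl(\zeta,\lambda(\varphi_i(\zeta_i+\zeta))\bigr)
$$
converge uniformly on $O$ to $\lambda'(x+\pi(\iota\zeta))$, which has a non-degenerate zero at $\zeta'$. So they have non-degenerate zeros tending to $\zeta'$. Near such a zero, the map is the pull-back of a system of local equations of $W$, and we obtain a good point. The $\mu$ good points are distinct because the graphs are disjoint.

\emph{Conclusion.}
If $N_i$ is the number of good points in $\BB(R_i)$, then $\int n\,d\nu_i\leq N_i/(R_i-1)^{2k}$. By lower semicontinuity, step 3 and \eqref{mean},
$$
\liminf\int n\,d\nu_i\geq\int n\,d\nu\geq\rho_W(L).\qedhere
$$
\end{proof}

\section{Proof of theorems \ref{main} and \ref{picard}.}

Let $\cE$ be given by lemma \ref{borel}, and suppose that theorem \ref{main} fails for $W$ and $Z$. Then there are $\epsilon>0$ and a sequence of radii $r\to\infty$ outside $\cE$ with
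\begin{equation}\label{contra}
T(r,W)>N(r,W\setminus Z)+t_{k-1}(r)\,\ell^{4m+9}+\epsilon T_k(r).
\end{equation}
Limits are taken along this sequence. As $T(r,W)\ll T_k(r)$, we have
\begin{equation}\label{small}
t_{k-1}(r)\ll\ell^{-4m-9}\,T_k(r).
\end{equation}
Put $\chi(y)=\log^+(r/|y|)$ and
$$
R=\ell^{2m+5/2},\qquad R'=\ell^{2m+3},\qquad\kappa=\max(\ell^{-1/(4m)},r^{-1/2}).
$$

\subsection{A set of typical points.}

Let $E$ run over the $k$-dimensional subspaces of $\CC^m$, with the invariant probability measure $dE$. The mean of the currents $[E]$ is $\alpha_0^{m-k}$ (Crofton's formula). Hence $t_{k-1}$, $t_k$, $T_k$ and $T(r,W)$ are the means of the same functions for the maps $f|_E$, and
$$
N(r,W\setminus Z)=\int\sum_{y\in Y\cap E}\chi(y)\,dE.
$$
On the space of pairs $(E,y)$ with $y\in E\cap\BB(r)$, we use the probability measure
$$
\mu_r=T_k(r)^{-1}\,\chi\cdot(f|_E)^*\omega^k\,dE.
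$$
For almost every pair, $L(E,y)=dF_y(E)$ has dimension $k$, and
\begin{equation}\label{expect}
\int\rho_W(L(E,y))\,d\mu_r=T(r,W)/T_k(r).
\end{equation}

\begin{lem}\label{typical}
Fix an abelian subvariety $B$. Each of the following holds with probability tending to $1$.
\begin{enumerate}
\item $F|_E$ has a flat chart $h$ of radius $R'$ at $y$, with values in $\BB(re^\delta)$.
\item $|y|\geq\kappa r$.
\item $\log\|s_B(f(y))\|\geq-\ell^{4m+4}$.
\end{enumerate}
\end{lem}
\begin{proof}
By normality, (1) is a closed condition on $(E,y)$. Apply theorem \ref{bloch} to the map $y\mapsto F(ry)$ on $E$, with $M=e^{O(\ell)}$, and integrate over $E$. The probability that (1) fails is
$$
\ll\bigl(1+\ell^{4m+8}\,t_{k-1}(r)\bigr)/T_k(r),
$$
which tends to zero by \eqref{small}.

Since $s^{-2k}t_k(s)$ is non-decreasing, we have
$$
T_k(\kappa r)\leq t_k(\kappa r)\leq(e\kappa)^{2k}t_k(r/e)\leq(e\kappa)^{2k}T_k(r).
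$$
The probability that (2) fails is $\bigl(T_k(\kappa r)+t_k(\kappa r)\log(1/\kappa)\bigr)/T_k(r)$, so it tends to zero.

The image of $\mu_r$ in $\CC^m$ is $T_k(r)^{-1}\chi\,f^*\omega^k\wedge\alpha_0^{m-k}$. By lemma \ref{borel}(3), its density with respect to the uniform probability measure on $\BB(r)$ is
$$
\ll\ell^{4m+2}\kappa^{-2(m-k)}\log(1/\kappa)\ll\ell^{4m+5/2}
$$
where $|y|\geq\kappa r$. By proposition \ref{prox}, (3) fails on a proportion $O(\ell^{-4m-3})$ of $\BB(r)$. So the probability that (2) holds and (3) fails is $O(\ell^{-1/2})$.
\end{proof}

There are countably many $B$. By a diagonal argument, we find sets $G_r$ with $\mu_r(G_r)\to1$ on which (1) and (2) hold, and on which (3) holds for each $B$ once $r$ is large enough.

\subsection{End of the proof of theorem \ref{main}.}

Let $(E,y)\in G_r$, with flat chart $h$, and put $\theta=4R/R'=4\ell^{-1/2}$. On $\BB(4R)$, the derivative of $F\circ h$ is within $\theta$ of an isometric embedding. The estimates which follow are uniform on $G_r$.

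We first compare weights. Let $y'\in h(\BB(2R))$ and $r'=re^\delta$. The Schwarz--Pick lemma for $h\colon\BB(R')\lto\BB(r')$ gives
$$
|y'-y|\ll\theta r=o(|y|),\qquad r'-|y'|=(1+o(1))(r'-|y|).
$$
Hence $|y'|>1$ and $\log(r'/|y'|)=(1+o(1))\log(r'/|y|)$. It follows that
\begin{equation}\label{weight}
\chi(y')\geq\chi(y)-o(1)\bigl(\chi(y)+\delta\bigr).
\end{equation}

Say that two points of $E$ are \emph{neighbours} if they are joined by a path in $E$ whose image under $F$ has length less than $(1+\theta)R$. Every point of $h(\BB(R))$ is a neighbour of $y$, and every neighbour $y'$ of $y$ lies in $h(\BB(2R))$. The neighbours of such a $y'$ lie in the image under $h$ of a ball of radius $(1+o(1))R$. They therefore form a set of volume at most $(1+o(1))R^{2k}$ for $(f|_E)^*\omega^k$.

We claim that $y$ has at least $(\rho_W(L(E,y))-o(1))R^{2k}$ neighbours in $Y\cap E$. Otherwise there is a sequence of pairs for which the count falls short by a fixed multiple of $R^{2k}$. Passing to a subsequence, we may assume that the isometries $d(F\circ h)_0$ converge. As $\ell^{4m+4}=o(R^2)$, proposition \ref{nearly} applies to the maps $F\circ h$. The chart $h$ sends good points of $f\circ h$ in $\BB(R)$ injectively into $Y\cap E$, and $\rho_W$ is continuous. This is a contradiction, and the claim is proved.

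Now sum $\chi(y')$ over the neighbours $y'\in Y\cap E$ of $y$, and integrate over $G_r$ against $(f|_E)^*\omega^k\,dE$. By Fubini's theorem and the bound on volumes, the result is at most $(1+o(1))R^{2k}N(r,W\setminus Z)$. By the claim and \eqref{weight}, it is at least
$$
R^{2k}\int_{G_r}\Bigl(\rho_W(L(E,y))\,\chi(y)-o(1)\bigl(\chi(y)+\delta\bigr)\Bigr)(f|_E)^*\omega^k\,dE.
$$
The function $\rho_W$ is bounded, $\mu_r(G_r)\to1$, and $\delta\,t_k(r)\leq eT_k(r)$ by lemma \ref{borel}(2). Using \eqref{expect}, we obtain
$$
N(r,W\setminus Z)\geq T(r,W)-o(T_k(r)).
$$
This contradicts \eqref{contra} and proves theorem \ref{main}.

\subsection{Proof of theorem \ref{picard}.}

The image of $f$ is Zariski dense. This is clear if $k=n$, and it follows from the Bloch--Ochiai theorem if $A$ is simple.

Next, $\rho_W(L)>0$ for every $k$-plane $L$. This is clear if $k=n$. Suppose that $A$ is simple and that $\rho_W(L)=0$. By \eqref{rho}, applied in $A$, the plane $L$ is nowhere transverse to $W$. The projection of $\pi^{-1}(W)$ to $\CC^n/L$ then has rank less than $\dim W$. So $\pi^{-1}(W)$ contains a connected submanifold $\Sigma$ of positive dimension lying in a translate of $L$. Theorem \ref{ax} gives $k+\dim W\geq\dim\Sigma+n$, which is absurd.

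By compactness of the Grassmannian, $T(r,W)\gg T_k(r)$. Condition \eqref{growth} holds along a sequence of radii outside $\cE$, and along this sequence theorem \ref{main} gives $N(r,W\setminus Z)\geq(1-o(1))T(r,W)$. In particular $f(\CC^m)$ meets $W\setminus Z$ for every $Z$, which is the assertion of Zariski density. For $k=n$ we may take $W$ to be any point of $A$, so $f$ is surjective.

\end{document}
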